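\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{mainlem}[subsubsection]{Main Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\wh}{\widehat}
\nc{\BC}{{\mathbb C}}
\nc{\BZ}{{\mathbb Z}}
\nc{\BQ}{{\mathbb Q}}
\nc{\BG}{{\mathbb G}}
\nc{\BV}{{\mathbb V}}
\nc{\BW}{{\mathbb W}}
\nc{\CW}{{\mathcal W}}
\nc{\CO}{{\mathcal O}}
\nc{\CF}{{\mathcal F}}
\nc{\bC}{{\mathbf C}}
\nc{\bD}{{\mathbf D}}
\nc{\bH}{{\mathbf H}}
\nc{\fg}{{\mathfrak g}}
\nc{\fb}{{\mathfrak b}}
\nc{\fk}{{\mathfrak k}}
\nc{\fl}{{\mathfrak l}}
\nc{\fp}{{\mathfrak p}}
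\nc{\fu}{{\mathfrak u}}
\nc{\fa}{{\mathfrak a}}
\nc{\fri}{{\mathfrak i}}
\nc{\LG}{{\mathfrak L(G)}}
\nc{\ppart}{(\!(t)\!)}
\nc{\qqart}{[\![t]\!]}
\nc{\KM}{\on{KM}}
\nc{\Av}{\on{Av}}
\nc{\Rep}{\on{Rep}}
\nc{\Vect}{\on{Vect}}
\nc{\Funct}{\on{Funct}}
\nc{\Whit}{\on{Whit}}
\nc{\Cos}{\on{Cos}}
\nc{\Kos}{\on{Kos}}
\nc{\Fl}{\on{Fl}}
\nc{\Sym}{\on{Sym}}
\nc{\Hom}{\on{Hom}}
\nc{\Cone}{\on{Cone}}
\nc{\oblv}{\on{oblv}}
\nc{\RG}{\on{R\Gamma}}
\nc{\md}{\text{-}\mathrm{mod}}
\nc{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Affine Harish-Chandra bimodules as modules over W-algebras]{Affine Harish-Chandra bimodules \\ as modules over W-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

For a simply-laced group, we describe all loop group equivariant functors between the categories of Kac-Moody representations at two adjacent levels: they are modules over a W-algebra. No bound is imposed on the ramification.

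\ssec{Where does the statement come from?}

\sssec{}

Let $G$ be a simple, simply connected and simply-laced group with Coxeter number $h$, and let $\LG$ be its loop group. Let $\KM_\kappa$ be the DG category of Kac-Moody representations at level $\kappa\in\BC$, normalized so that $\kappa=0$ is critical.

\medskip

A category $\bC$ acted on by $\LG$ at level $\kappa$ has a \emph{Whittaker model} $\Whit(\bC)$ and a \emph{Kac-Moody model} $\Funct_\LG(\KM_\kappa,\bC)$. The local quantum geometric Langlands conjecture \cite{Ga} predicts a duality of categorical representations that interchanges the two. In particular, the category
\begin{equation} \label{e:HC}
\Funct_\LG(\KM_\kappa,\KM_\kappa)
\end{equation}
of \emph{affine Harish-Chandra bimodules} should be the bi-Whittaker category of the dual group. As $\kappa\to\infty$, this becomes the conjecture on quasi-coherent sheaves on the stack of local systems on the punctured disc that is discussed in the introduction to \cite{CFGY}.

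\sssec{}

The Whittaker model of $\KM_\kappa$ is known. By Raskin's affine Skryabin theorem \cite{Ra1}, it is the category $\CW_\kappa\md$ of modules over the principal W-algebra.

\medskip

Kac-Moody models have been harder to compute. They are categories of \emph{weak} $\LG$-invariants, twisted by a power of the determinant central extension. Chen, Fu, Gaitsgory and Yang \cite[Sect. 10]{CFGY} study such invariants for the category $\Vect$. For a positive twist, they obtain the category of modules over the integrable vertex algebra. For a negative twist, they observe that the forgetful functor to vector spaces is zero, and deduce that the coherent version of their main theorem is false.

\medskip

The twist that occurs in \eqref{e:HC} is $-2h$. We will show that at the next twist, $-2h-1$, the weak invariants of $\KM_\kappa$ are nevertheless modules over a vertex algebra.

\sssec{}

The determinant line bundle identifies actions at level $\kappa+1$ with actions at level $\kappa$. The category in question is then $\Funct_\LG(\KM_{\kappa+1},\KM_\kappa)$.

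\medskip

This shift of level and Langlands duality are expected to generate an action of $SL_2(\BZ)$, see \cite{FrG}. The element $\kappa\mapsto\kappa/(\kappa+1)$ should send $\KM_\kappa$ to $\KM_{\kappa/(\kappa+1)}$, and should turn $\Funct_\LG(\KM_{\kappa+1},-)$ into $\Whit(-)$. So, up to the contribution of the center $Z(G)$, one expects
\begin{equation} \label{e:prediction}
\Funct_\LG(\KM_{\kappa+1},\KM_\kappa)\simeq\Whit(\KM_{\kappa/(\kappa+1)}).
\end{equation}

\ssec{What is proved, and how?}

\sssec{}

Let $L$ be the basic (level one) integrable representation, and let $\BV_0$ be the vacuum module at level $\kappa$. The \emph{coset vertex algebra} of Goddard, Kent and Olive \cite{GKO} is
$$\Cos_\kappa:=(\BV_0\otimes L)^{G\qqart}.$$
Let $\Cos_\kappa\md$ be the renormalized derived category of all its smooth modules (Sect. \ref{sss:ren}).

\begin{thm} \label{t:intro} \hfill

\smallskip

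\noindent{\em(a)} For every $\kappa\in\BC$, the category $\Funct_\LG(\KM_{\kappa+1},\KM_\kappa)$ is equivalent to a direct sum of $|Z(G)|$ copies of $\Cos_\kappa\md$.

\smallskip

\noindent{\em(b)} If $\kappa\notin\BQ\cap[-1,0)$, it is equivalent to a direct sum of $|Z(G)|$ copies of
$$\CW_{\kappa/(\kappa+1)}\md\simeq\Whit(\KM_{\kappa/(\kappa+1)}).$$
\end{thm}

Part (b) confirms \eqref{e:prediction}. It includes all irrational levels, all positive levels and the critical level.

\sssec{}

The equivalence is given by tensoring with $L$ and taking semi-infinite cohomology. Let $\BV_m$ be the module induced from $t^m\fg\qqart$, and let $\Av(\BV_m)$ be its average over the loop group. A vanishing theorem of Fishel, Grojnowski and Teleman shows that the functor sends $\Av(\BV_m)$ to a generalized vacuum module of $\Cos_\kappa$. Three steps remain.

\medskip

First, we show that the objects $\Av(\BV_m)$ generate the block of trivial central character. The point is that the weights of level $-1$ with finite part in the root lattice form one orbit of the affine Weyl group.

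\medskip

Second, we show that semi-infinite cohomology detects the vanishing of certain compact objects. A priori, information could be lost at cohomological degree $-\infty$, as in the counterexample of \cite{CFGY}. We exclude this by an estimate on Schubert cells (Main Lemma \ref{l:main}). A cell at distance $|\lambda|$ from the base point contributes only in weights at least
$$(2h+1)\frac{|\lambda|^2}{2}-h\frac{|\lambda|^2}{2}-h\frac{|\lambda|^2}{2}-O(1+|\lambda|).$$

Third, we use this to show that $\Av(\BV_m)$ is a Koszul complex built from $\Av(\BV_{m+1})$ and Casimir operators. This relation is false before averaging. It implies full faithfulness.

\ssec{Scope, and earlier work}

\sssec{}

We do not prove the local quantum Langlands conjecture, and we do not compute \eqref{e:HC} itself. For that category the number $2h+1$ above is replaced by $2h$, and the quadratic term disappears. For rational $\kappa\in(-1,0)$, we do not identify $\Cos_\kappa$ with a W-algebra.

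\sssec{}

The isomorphism between $\Cos_\kappa$ and a W-algebra is due to Arakawa, Creutzig and Linshaw \cite{ACL}. We use it only to pass from (a) to (b). The closest categorical result is the theorem of \cite{Ra1}, which computes the right-hand side of \eqref{e:prediction}. From there we take the idea of corepresenting the fiber functor by a tower of generators. The foundations for weak actions are those of \cite{Ra2}.

\medskip

Affine Harish-Chandra bimodules in the tamely ramified setting are studied in \cite{CD}, and the coset construction is applied to Kazhdan-Lusztig categories of W-algebras in \cite{CDN}. We know of no earlier description, for a non-abelian group, of a full category of equivariant functors between Kac-Moody categories.

\sssec{}

The reflection argument of Sect. \ref{s:gen} is an affine version of Bezrukavnikov's treatment of line bundles on the Springer resolution \cite{Be}. Its numerical counterpart is the computation of level one coinvariants of the double affine Hecke algebra, see \cite{CM}. The idea that a non-zero level suppresses distant strata appears in \cite{TW}. A relation between the Brylinski filtration on $L$ and W-algebras is established in \cite{GSV}.

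\ssec{Plan of the paper}

Sect. \ref{s:back} recalls weak invariants, and Sect. \ref{s:coset} treats the coset algebra. In Sect. \ref{s:statement} we construct the functor and reduce the main theorem to two assertions. The first is proved in Sect. \ref{s:gen}, and the second in Sects. \ref{s:estimate}--\ref{s:ff}. Theorem \ref{t:intro} is deduced in Sect. \ref{s:appl}.

\ssec{Conventions}

\sssec{}

The ground field is $\BC$. We write $\Hom$ for the complex of morphisms in a DG category. A \emph{thick} subcategory is one closed under shifts, cones and retracts.

\medskip

Let $T\subset B\subset G$ be a maximal torus and a Borel subgroup. We write $r$ for the rank, $W$ for the Weyl group, $Q$ for the root lattice and $\theta$ for the highest root. The invariant form is normalized by $(\theta,\theta)=2$, so that
\begin{equation} \label{e:Killing}
\sum_{\alpha>0}(\alpha,\lambda)^2=h|\lambda|^2.
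\end{equation}
Let $P_1,\dots,P_r$ be homogeneous generators of $\Sym(\fg)^G$, of degrees $d_i\leq h$.

\sssec{}

Set $K=G\qqart$ and $\fk_m=t^m\fg\qqart$. Let $I\subset K$ be the Iwahori subgroup, $\fri$ its Lie algebra, and $\Fl=\LG/I$. Let $I_0,\dots,I_r$ be the minimal parahoric subgroups, with Lie algebras $\fp_0,\dots,\fp_r$.

\medskip

For a subgroup $P\subset\LG$, let $\wh P$ be its preimage in the basic central extension. We have $\wh K=K\times\BG_m$. A character of $\wh I$ is a pair $\mu=(\nu,k)$, with \emph{finite part} $\nu$ and \emph{level} $k$. Set $\Lambda_0=(0,1)$ and $\wh\rho=(\rho,h)$. The simple affine roots are $\alpha_0,\dots,\alpha_r$, where
$$\alpha_0=(-\theta,0),\qquad \langle\mu,\alpha_0^\vee\rangle=k-(\nu,\theta).$$

\section{Background on weak invariants} \label{s:back}

This section collects the facts that we need from \cite{FG} and \cite[Sects. 5--9]{Ra2}.

\ssec{Kac-Moody modules}

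\sssec{}

For $x\in\fg$ write $x_a=xt^a$. The Kac-Moody algebra at level $\kappa$ has the relations
$$[x_a,y_b]=[x,y]_{a+b}+(\kappa-h)\,a\,\delta_{a+b,0}\,(x,y).$$
The group $\LG$ acts on it by automorphisms. The \emph{energy} grading assigns to $x_a$ the value $-a$.

\medskip

For an open $I$-stable subalgebra $\fl\subset\fg\qqart$, let $\BV(\fl)$ be the module induced from the trivial $\fl$-module. It is $I$-equivariant via the adjoint action. The modules $\BV_m:=\BV(\fk_m)$ are $K$-equivariant. The category $\KM_\kappa$ is the ind-completion of the thick subcategory that they generate in the derived category of smooth modules.

\sssec{}

If $\fl'\subset\fl$ is an open $I$-stable ideal, we have a finite equivariant Chevalley resolution
\begin{equation} \label{e:Chevalley}
\BV(\fl')\otimes\ext^\bullet(\fl/\fl')\overset{\sim}\to\BV(\fl).
\end{equation}

\ssec{Weak invariants and averaging} \label{ss:weak}

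\sssec{}

Let $\bC$ carry a weak action of $\LG$, and let $P$ be a parahoric subgroup or $\LG$ itself. We denote by $\bC^P_k$ the category of weakly $\wh P$-equivariant objects on which the central $\BG_m$ acts with weight $k$. Set $\Rep(P)_k=\Vect^P_k$.

\medskip

The splitting of $\wh K$ identifies the categories $\bC^K_k$ for different $k$. We write $\RG(K,-)$ for the colimit-preserving functor $\Hom_{\Rep(K)}(\BC,-)$. On bounded below complexes it is group cohomology.

\sssec{}

Let $P$ be $I$ or $K$. The category $(\KM_\kappa)^P_k$ is compactly generated by the objects $\BV_m\otimes E$, where $E$ is a finite-dimensional representation of $\wh P$ of level $k$. Its bounded below part is the bounded below derived category of equivariant smooth modules.

\medskip

The forgetful functor $U:\KM_\kappa\to\Vect$ is weakly equivariant, and
\begin{equation} \label{e:corep P}
\colim_m\Hom(\BV_m\otimes E,X)\simeq\Hom_{\Rep(P)_k}(E,UX).
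\end{equation}
Indeed, this is clear for bounded below $X$, and both sides preserve colimits.

\sssec{} \label{sss:Av}

For $P\subset P'$, the forgetful functor $\bC^{P'}_k\to\bC^P_k$ is conservative and preserves colimits. Since $P'/P$ is ind-proper, it has a left adjoint $\Av^{P\to P'}$. This adjoint satisfies the projection formula and commutes with equivariant functors.

\medskip

For $M\in\bC^I_k$, let $\widetilde M$ be the family over $\Fl$ whose fiber at $g$ is the twist $g\cdot M$. For an $I$-equivariant ind-coherent sheaf $\CF$ on $\Fl$, set
$$\CF\star M:=\Gamma(\Fl,\CF\otimes\widetilde M).$$
This action of the weak Hecke category encodes the weak action of $\LG$. In particular, $\bC^\LG_k$ is the category of modules over the monad
\begin{equation} \label{e:monad}
M\mapsto\omega_{\Fl}\star M=\colim_Y\,\omega_Y\star M,
\end{equation}
where $Y$ runs over the closed $I$-stable subschemes of $\Fl$, and $\omega_Y$ is the dualizing complex.

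\medskip

We write $\Av$ for both $\Av^{I\to\LG}$ and $\Av^{K\to\LG}$. They agree on $K$-equivariant objects, because $\Gamma(G/B,\omega_{G/B})=\BC$.

\sssec{}

Weak coinvariants of $\LG$ are identified with weak invariants twisted by the modular character, which is the Tate central extension:
\begin{equation} \label{e:modular}
\bC_{\LG,\mathrm{weak}}\simeq\bC^\LG_{-2h}.
\end{equation}
Here the projection from $K$-coinvariants corresponds to $\Av$. For $\bC=\Vect$ we obtain a colimit-preserving functor of \emph{semi-infinite cohomology}
\begin{equation} \label{e:int}
{\textstyle\int}:\Rep(\LG)_{-2h}\to\Vect,\qquad {\textstyle\int}\circ\Av\simeq\RG(K,-).
\end{equation}

From now on we set
$$\chi:=-2h-1.$$
By the affine Borel-Weil theorem \cite[Ch. VIII]{Ku}, the object $\Av(\BC)\in\Rep(\LG)_1$ is the basic representation $L$. So the projection formula gives
\begin{equation} \label{e:int L}
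{\textstyle\int}(X\otimes L)\simeq\RG(K,X),\qquad X\in\Rep(\LG)_\chi.
\end{equation}

\ssec{The category of bimodules}

\sssec{}

For a category $\bC$ with a strong action at level $\kappa'$, the category $\Funct_\LG(\KM_{\kappa'},\bC)$ is that of weak coinvariants of $\bC$. To regard $\KM_\kappa$ as a category of level $\kappa+1$, one twists its action by the inverse of the basic extension. Hence, \eqref{e:modular} gives
$$\Funct_\LG(\KM_{\kappa+1},\KM_\kappa)\simeq(\KM_\kappa)^\LG_\chi=:\bH_\kappa.$$
We work with the right-hand side. All averaging below is at the twist $\chi$.

\sssec{}

The center $Z(G)$ acts trivially on the Kac-Moody algebra. So $\bH_\kappa$ is a direct sum of blocks, indexed by the characters of $Z(G)$. We denote by $\bH^0_\kappa$ the block of the trivial character. We define $\Rep(\LG)^0_\chi$ in the same way.

\ssec{A consequence of Borel-Weil-Bott}

\sssec{}

For a character $\mu$ of $\wh I$, set $D_i(\mu)=\Av^{I\to I_i}(\BC_\mu)$. This is the cohomology of a shifted line bundle on $I_i/I\simeq\mathbb P^1$. Therefore
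\begin{equation} \label{e:BWB}
D_i(\mu)=0 \ \text{ if } \langle\mu,\alpha_i^\vee\rangle=-1,\qquad
D_i(s_i\mu-\alpha_i)\simeq D_i(\mu)[1] \ \text{ if } \langle\mu,\alpha_i^\vee\rangle\geq0.
\end{equation}

\begin{lem} \label{l:Rep}
Let $E\in\Rep(K)$ have trivial action of $Z(G)$. If $\RG(K,E\otimes L)=0$, then $\Av(E)=0$ in $\Rep(\LG)_\chi$.
\end{lem}

\begin{proof}
By \eqref{e:int L}, \eqref{e:int} and the projection formula,
$$\Hom(\Av(\BC),\Av(E))\simeq{\textstyle\int}(\Av(E)\otimes L)\simeq\RG(K,E\otimes L).$$
So it suffices to show that $\Av(\BC)$ generates $\Rep(\LG)^0_\chi$.

\medskip

This category is generated by the objects $\Av(\BC_\mu)$ with $\mu=(\nu,\chi)$ and $\nu\in Q$. The weight $\mu+\wh\rho$ has negative level $-h-1$, so it is conjugate to an antidominant weight. By \eqref{e:BWB}, we only need those $\mu$ for which $\mu+\wh\rho$ is regular antidominant. Then $-\mu-2\wh\rho$ is dominant of level one with finite part in $Q$, so it equals $\Lambda_0$. Thus $\nu=-2\rho$, and $\Av^{I\to K}(\BC_\mu)=\BC[\dim G/B]$.
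\end{proof}

\section{The coset algebra and its modules} \label{s:coset}

In this section we compute $\RG(K,\BV_m\otimes L)$ and characterize it by a universal property.

\ssec{The classical limit}

\sssec{}

We refer to the PBW filtration on $\BV_m$ as the filtration by \emph{degree}, and we put $L$ in degree $0$. The associated graded of $\BV_m$ is
$$\CO_m:=\Sym(\fg\ppart/\fk_m).$$
Substitute $\sum_ax_az^{-a-1}$ for each $x\in\fg$ in $P_i$, and write the result as $\sum_jP_{i,j}z^{-j-d_i}$. The element $P_{i,j}\in\CO_m$ is $K$-invariant, of degree $d_i$ and energy $-j$. It vanishes for $j>(m-1)d_i$. The remaining ones are algebraically independent, since the map $\fg^*\to\fg^*/\!/G$ has a section. Set
$$R_m:=\BC[P_{i,j}\,:\,j\leq(m-1)d_i]\subset\CO_m.$$

The shift $x_a\mapsto x_{a-m}$ is a $K$-equivariant isomorphism $\CO_m\simeq\CO_0$, and it takes $R_m$ to $R_0$. We quote the following result.

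\begin{thm}[{\cite[Ch. III]{FGT}}] \label{t:FGT}
We have $H^q(K,\CO_0\otimes L)=0$ for $q>0$.
\end{thm}

\begin{rem}
One can also start from the Iwahori version \cite[Theorem 2.3]{Sl}, which gives
$$H^{q}(I,\Sym(\fg\ppart/\fri)\otimes L)=0,\qquad q>0.$$
By \eqref{e:Kostant} below, this cohomology is that of the Koszul complex of $\RG(K,\CO_1\otimes L)$ with respect to $P_{1,0},\dots,P_{r,0}$. The theorem follows by induction on the degree.
\end{rem}

The invariants can now be read off from the Euler characteristic (cf. \cite{FGT}, \cite{GSV}).

\begin{prop} \label{p:classical}
For every $m\geq0$, the complex $\RG(K,\CO_m\otimes L)$ equals $R_m\otimes|0\rangle$, placed in cohomological degree $0$.
\end{prop}

\begin{proof}
We may assume that $m=0$. By Theorem \ref{t:FGT}, it suffices to compare Euler characteristics with respect to the energy grading, whose components are finite-dimensional.

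\medskip

The cohomology is computed by $(\ext^\bullet\fk_1^*\otimes\CO_0\otimes L)^G$. As graded $G$-modules, $\fk_1^*\simeq\fg\ppart/\fk_0$. So the first two factors cancel, and the Euler characteristic is the character of $L^G$. By the lattice realization of $L$ and the Weyl denominator formula, this character is
$$\frac{\sum_{w\in W}(-1)^wq^{|\rho-w\rho|^2/2}}{\prod_{n\geq1}(1-q^n)^r}
=\frac{\prod_{\alpha>0}(1-q^{(\rho,\alpha)})}{\prod_{n\geq1}(1-q^n)^r}
=\prod_{i=1}^r\prod_{n\geq d_i}\frac1{1-q^n}.$$
The last equality holds because the number of roots of height $n$ is the number of indices $i$ with $d_i>n$. The result is the character of $R_0$.
\end{proof}

\ssec{Generalized vacuum modules}

\sssec{}

By Proposition \ref{p:classical}, the complex $\RG(K,\BV_m\otimes L)$ is concentrated in cohomological degree $0$, where it equals
$$\BW_m:=(\BV_m\otimes L)^K,\qquad \on{gr}\BW_m=R_m.$$
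Let $v_m=1\otimes|0\rangle\in\BW_m$. The space $\BW_0=\Cos_\kappa$ is a vertex subalgebra of $\BV_0\otimes L$, and each $\BW_m$ is a module over it.

\medskip

Choose lifts $w^i\in\Cos_\kappa$ of $P_{i,-d_i}$, of energy and degree $d_i$. They strongly generate $\Cos_\kappa$. For a homogeneous $a\in\Cos_\kappa$, let $\Delta(a)$ be its energy, and let $a_j$ be the mode of $a$ that lowers energy by $j$. The degree of $a$ is at most $\Delta(a)$, and $w^i_j$ acts on $\on{gr}\BW_m$ as multiplication by $P_{i,j}$.

\sssec{}

By a smooth $\Cos_\kappa$-module we mean a vertex algebra module with no grading or finiteness condition. For $m\geq1$, we call a vector $v$ in such a module \emph{$m$-bounded} if
$$a_jv=0\quad\text{for all homogeneous $a$ and all } j>(m-1)\Delta(a).$$

\begin{lem} \label{l:universal} \hfill

\smallskip

\noindent{\em(a)} Every vector of a smooth module is $m$-bounded for some $m$.

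\smallskip

\noindent{\em(b)} For $m\geq1$, evaluation on $v_m$ identifies homomorphisms $\BW_m\to N$ with $m$-bounded vectors of $N$.
\end{lem}

\begin{proof}
We use two standard facts. The modes of a derivative $\partial a$ are multiples of the modes of $a$ with the same index. The commutator $[a_j,b_s]$ is a linear combination of modes $c_{j+s}$ with $\Delta(c)<\Delta(a)+\Delta(b)$.

\medskip

(a) Choose $m$ so that the condition holds for $a=w^1,\dots,w^r$. We prove it for all $a$ by induction on $\Delta(a)$. It holds for the vacuum vector and passes to derivatives. So it remains to treat $a=b_{(-1)}c$, with $b$ and $c$ of positive energy. Then
$$a_j=\sum_{s\leq-\Delta(b)}b_sc_{j-s}+\sum_{s>-\Delta(b)}c_{j-s}b_s.$$
Let $j>(m-1)\Delta(a)$. The first sum kills $v$, and so do the terms with $s>(m-1)\Delta(b)$. In the other terms $c_{j-s}v=0$. Hence $c_{j-s}b_sv=[c_{j-s},b_s]v$, which vanishes by induction.

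\medskip

(b) Elements of $R_m$ of degree at most $p$ have energy at least $-(m-1)p$. The vector $a_jv_m$ has degree at most $\Delta(a)$ and energy $-j$. So $v_m$ is $m$-bounded.

\medskip

Let $v\in N$ be $m$-bounded, and let $N'\subset\BW_m\oplus N$ be generated by $v'=(v_m,v)$. Filter $N'$ by the spans of the vectors $a^1_{j_1}\cdots a^s_{j_s}v'$ with $\sum\Delta(a^i)\leq p$. By strong generation and the two facts above, $\on{gr}N'$ is generated from $v'$ by the commuting operators $w^i_j$. So $N'$ is spanned by the ordered monomials in the $w^i_j$ with $j\leq(m-1)d_i$, applied to $v'$. Their images in $\BW_m$ form a basis. Thus $N'\to\BW_m$ is bijective, and $N'$ is the graph of the required homomorphism.
\end{proof}

\sssec{} \label{sss:ren}

Let $\bD$ be the derived category of smooth $\Cos_\kappa$-modules, and let $\oblv:\bD\to\Vect$ be the forgetful functor. Applying Lemma \ref{l:universal} to an injective resolution, we see that evaluation on the vectors $v_m$ gives
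\begin{equation} \label{e:corep W}
\colim_m\Hom_\bD(\BW_m,N)\simeq\oblv(N)
\end{equation}
for bounded below $N$.

\medskip

We define $\Cos_\kappa\md$ to be the ind-completion of the thick subcategory of $\bD$ generated by the modules $\BW_m$, $m\geq0$.

\section{Statement of the main theorem} \label{s:statement}

\ssec{From bimodules to modules over the coset algebra}

\sssec{}

For a smooth Kac-Moody module $M$, the space $M\otimes L$ is a smooth $\Cos_\kappa$-module. The fields of $\Cos_\kappa$ commute with the diagonal currents. Since $\LG$ is connected, they are invariant under its diagonal adjoint action. So, for a point $g$ of the central extension, the operator $\on{id}\otimes g$ is an isomorphism of $\Cos_\kappa$-modules
$$M\otimes L\to(g\cdot M)\otimes L.$$

It follows that the exact functor $M\mapsto M\otimes L$ commutes with convolution by coherent sheaves, on the bounded below derived categories of equivariant objects. Restricting to compact objects and ind-extending, we obtain a functor
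$$(\KM_\kappa)^I_\chi\to\bD\otimes\Rep(I)_{\chi+1}$$
of modules over the weak Hecke category.

\sssec{}

We pass to modules over the monad \eqref{e:monad}. Since $\chi+1=-2h$, we can then apply \eqref{e:int}. This defines
$$\Psi:\bH_\kappa\to\bD\otimes\Rep(\LG)_{-2h}\xrightarrow{\on{Id}\otimes\int}\bD.$$
For a compact $K$-equivariant object $M$, we have $\Psi(\Av(M))\simeq\RG(K,M\otimes L)$. In particular,
$$\Psi(\Av(\BV_m))\simeq\BW_m.$$

Here is the precise form of our result.

\begin{thm} \label{t:main}
For every $\kappa\in\BC$, the functor $\Psi$ identifies the compact objects of $\bH^0_\kappa$ with the thick subcategory of $\bD$ generated by the modules $\BW_m$. Hence, it induces an equivalence
$$\bH^0_\kappa\simeq\Cos_\kappa\md.$$
\end{thm}

\ssec{Reduction to two assertions}

\sssec{}

The objects $\Av(\BV_m)$ are compact. So Theorem \ref{t:main} follows from the next two statements.

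\begin{thm} \label{t:gen}
The objects $\Av(\BV_m)$ with $m\geq2h$ generate $\bH^0_\kappa$.
\end{thm}

\begin{thm} \label{t:ff}
For $m,n\geq2h$, the map
\begin{equation} \label{e:comparison}
\Hom_{\bH_\kappa}(\Av(\BV_m),\Av(\BV_n))\to\Hom_\bD(\BW_m,\BW_n)
\end{equation}
induced by $\Psi$ is an isomorphism.
\end{thm}

One part of Theorem \ref{t:ff} is formal.

\begin{lem} \label{l:colimit}
For fixed $n$, the maps \eqref{e:comparison} induce an isomorphism on the colimits over $m$. Both colimits are $\RG(K,\BV_n\otimes L)$.
\end{lem}

\begin{proof}
By \eqref{e:corep P} and \eqref{e:int L}, for $X\in\bH_\kappa$ we have
$$\colim_m\Hom(\Av(\BV_m),X)\simeq\RG(K,UX)\simeq{\textstyle\int}(UX\otimes L)\simeq\oblv\Psi(X).$$
By the Yoneda lemma, the $m$-th component of this map is evaluation on a vector of $\BW_m$. That vector is the image of
$$\on{id}\in\Hom_{\Rep(\LG)_\chi}(\Av(\BC),\Av(\BC))\simeq\RG(K,L)$$
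under the inclusion $\BC\to\BV_m$ of the generator. Since $L^K=\BC|0\rangle$, it equals $cv_m$, with $c\neq0$ independent of $m$. Now compare with \eqref{e:corep W}.
\end{proof}

\section{Proof of Theorem \ref{t:gen}: reflections} \label{s:gen}

In this section we move line bundles around by the affine Weyl group until only one is left.

\ssec{The relation attached to a simple reflection}

\sssec{}

Fix $n\geq1$. For $\eta=(\nu,-1)$ with $\nu\in Q$, the character $\eta-2\wh\rho$ has level $\chi$. Set
$$A(\eta):=\Av\bigl(\BV(t^n\fri)\otimes\BC_{\eta-2\wh\rho}\bigr).$$
As $\eta$ and $n\geq2h$ vary, these objects generate $\bH^0_\kappa$. This follows from \eqref{e:Chevalley}, the conservativity in Sect. \ref{sss:Av}, and the fact that finite-dimensional representations of $\wh I$ are filtered by characters.

\medskip

So it suffices to show that every $A(\eta)$ lies in the thick subcategory generated by $\Av(\BV_{n+1})$.

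\begin{lem} \label{l:reflection}
Let $0\leq i\leq r$. Suppose that a thick subcategory contains $A(\eta')$ for all $\eta'\in\eta+\BZ\alpha_i$ strictly between $\eta$ and $s_i\eta$. Then it contains $A(\eta)$ if and only if it contains $A(s_i\eta)$.
\end{lem}

\begin{proof}
We have $t^n\fri\subset t^n\fp_i\subset\fri$, and $t^n\fp_i/t^n\fri$ is a line of weight $-\alpha_i$. So \eqref{e:Chevalley} is an exact sequence
$$0\to\BV(t^n\fri)\otimes\BC_{-\alpha_i}\to\BV(t^n\fri)\to\BV(t^n\fp_i)\to0.$$
The last module is $I_i$-equivariant, because the Kac-Moody cocycle vanishes on $\fp_i\times t^n\fp_i$. By the projection formula,
$$\Cone\bigl(A(\eta-\alpha_i)\to A(\eta)\bigr)\simeq\Av^{I_i\to\LG}\bigl(\BV(t^n\fp_i)\otimes D_i(\eta-2\wh\rho)\bigr).$$

Let $p=\langle\eta,\alpha_i^\vee\rangle$. By symmetry we may assume that $p\geq1$. For $\mu=\eta-2\wh\rho$ we have
$$\langle\mu,\alpha_i^\vee\rangle=p-2,\qquad s_i\mu-\alpha_i=(s_i\eta+\alpha_i)-2\wh\rho.$$
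If $p=1$, then \eqref{e:BWB} gives $A(s_i\eta)\simeq A(\eta)$. If $p\geq2$, it gives
$$\Cone\bigl(A(s_i\eta)\to A(s_i\eta+\alpha_i)\bigr)\simeq\Cone\bigl(A(\eta-\alpha_i)\to A(\eta)\bigr)[1].$$
In this case both $\eta-\alpha_i$ and $s_i\eta+\alpha_i$ lie strictly between $\eta$ and $s_i\eta$.
\end{proof}

\ssec{The induction}

\sssec{}

We claim that every $A(\eta)$ lies in the thick subcategory generated by $A(-\Lambda_0)$. We use induction on $|\nu|^2$. Let $\nu\neq0$.

\medskip

A reflection $s_i$ with $i\geq1$ preserves $|\nu|$, and the intermediate weights have smaller norm. So by Lemma \ref{l:reflection} we may assume that $\nu$ is antidominant. A non-zero minuscule weight does not lie in $Q$, so $(\nu,\theta)\leq-2$. Hence
$$p:=\langle\eta,\alpha_0^\vee\rangle=-1-(\nu,\theta)\geq1.$$
The finite part of $s_0\eta$ is $\nu+p\theta$, and $|\nu+p\theta|^2=|\nu|^2-2p$. By convexity, the intermediate weights also have norm smaller than $|\nu|$. Lemma \ref{l:reflection} completes the induction.

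\sssec{}

It remains to treat $A(-\Lambda_0)$. The Lie algebra $\fk_n/\fk_{n+1}\simeq\fg$ is abelian. So $\BV_{n+1}$ is a free right module over $\Sym(\fg)$, and
$$\BV(t^n\fri)=\BV_{n+1}\underset{\Sym(\fg)}\otimes\Sym(\fg/\fb).$$
The line bundle on $G/B$ attached to $\BC_{-2\rho}$ is the anticanonical one. By the theorems of Kostant and Hesselink on the nilpotent cone,
\begin{equation} \label{e:Kostant}
\RG(G/B,\Sym(\fg/\fb))\simeq\Sym(\fg)/(P_1,\dots,P_r),
\end{equation}
and $P_1,\dots,P_r$ is a regular sequence.

\medskip

Thus, up to a shift, $\Av^{I\to K}(\BV(t^n\fri)\otimes\BC_{-2\rho})$ is the Koszul complex of $\BV_{n+1}$ with respect to $r$ commuting $K$-equivariant endomorphisms. So $A(-\Lambda_0)$ lies in the thick subcategory generated by $\Av(\BV_{n+1})$.

\qed

\section{Towards Theorem \ref{t:ff}: an estimate on Schubert cells} \label{s:estimate}

The energy of $\BV_n$ is unbounded below when $n\geq2$. We correct this by adding a multiple of the degree, which requires passing to the Rees construction.

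\ssec{The Rees construction}

\sssec{}

Consider the algebra over $\BC[\hbar]$ with the relations
$$[x_a,y_b]=\hbar[x,y]_{a+b}+\hbar^2(\kappa-h)\,a\,\delta_{a+b,0}\,(x,y).$$
The group $\LG$ acts on it, with the central term of the adjoint action multiplied by $\hbar$. We define $\BV^\hbar(\fl)$ and $\BV^\hbar_m$ as before, and \eqref{e:Chevalley} remains valid.

\medskip

Convolution with a coherent sheaf preserves the thick subcategory generated by the objects $\BV^\hbar_m\otimes E$. Indeed, by the Bott-Samelson resolutions it suffices to consider sheaves on $I_i/I$, and there we can use the $I_i$-equivariant modules $\BV^\hbar(t^n\fp_i)$. So the weak Hecke category acts on the ind-completion. Let $\bH^\hbar$ be the category of modules over the monad \eqref{e:monad}. The formula \eqref{e:corep P} continues to hold.

\sssec{}

The algebra has two gradings. The element $x_a$ has energy $-a$ and degree $1$, and $\hbar$ has energy $0$ and degree $1$. In the rest of this section, modules and representations carry both gradings, where energy is compatible with the action of loop rotation on $\wh I$.

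\medskip

For graded compact objects $M'$ and $M$, the complex
\begin{equation} \label{e:H}
\mathsf H(M',M):=\Hom_{\bH^\hbar}(\Av(M'),\Av(M))=\colim_Y\Hom(M',\omega_Y\star M)
\end{equation}
is computed by Chevalley and \v Cech complexes. Hence, it is a bigraded complex of $\BC[\hbar]$-modules, and its derived fiber at $\hbar=1$ is the corresponding complex in $\bH_\kappa$.

\ssec{The estimate}

\sssec{}

Fix $n\geq1$, and define
$$\text{weight}:=\text{energy}+n\cdot\text{degree}.$$
Then $x_a$ has weight $n-a$, so $\BV^\hbar_n$ has non-negative weights. Let $\mathcal T_n$ be the thick subcategory of graded objects generated by the $\BV^\hbar_n\otimes E_0$, where $E_0$ is a finite-dimensional representation of $\wh I$ of level $\chi$.

\begin{mainlem} \label{l:main}
Let $M\in\mathcal T_n$, and let $E$ be a finite-dimensional representation of $\wh I$ of level $\chi$. There is a constant $b$ such that, for all $m'\geq m>n$ and $j\geq0$, the cohomology of
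$$\mathsf H\bigl(\BV^\hbar_{m'}\otimes\ext^j(\fk_m/\fk_{m'})\otimes E,\,M\bigr)$$
has weights $\geq j-b$.
\end{mainlem}

The assertion is stable under cones and retracts in $M$. So, for the proof, we assume that $M=\BV^\hbar_n\otimes E_0$.

\sssec{}

For $w$ in the affine Weyl group, let $C_w\subset\Fl$ be the Schubert cell. Its tangent and normal spaces at $w$ are
$$T_w=\fri/(\fri\cap w\fri),\qquad N_w=\fg\ppart/(\fri+w\fri).$$
Let $\fu_w$ be the pro-nilpotent radical of $\fri\cap w\fri$.

\medskip

Filter $\omega_{\Fl}$ by supports, and then filter the dualizing sheaf of the formal neighborhood of each cell by order. These filtrations are exhaustive. Their graded pieces are the direct images of $\omega_{C_w}\otimes\Sym^i(N_w)$. The source object in \eqref{e:H} is compact, so it suffices to bound the contribution of each piece, uniformly in $w$ and $i$.

\medskip

We compute this contribution by Shapiro's lemma. We use the Chevalley complex of $\fk_{m'}$ for maps out of $\BV^\hbar_{m'}$, and that of $\fu_w$ for the cohomology of the stabilizer of $w$. Up to a cohomological shift, we obtain the $\wh T$-invariants in
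\begin{equation} \label{e:cell}
(w\cdot M)\otimes\bigl(\Sym^i(N_w)\otimes\ext^\bullet\fu_w^*\bigr)\otimes E^*\otimes\det(T_w^*)\otimes
\bigl(\ext^j(\fk_m/\fk_{m'})^*\otimes\ext^\bullet\fk_{m'}^*\bigr),
\end{equation}
with a differential that preserves the gradings. Here duals are continuous duals.

\sssec{}

There is $\lambda\in Q$, depending on $w$, such that $w^{-1}$ changes the energy of a vector of $\wh T$-character $(\nu,k)$ by
$$(\nu,\lambda)+k\frac{|\lambda|^2}{2}.$$
It does not change the degree. In particular, it does not change the weight of a $\wh T$-invariant vector. So we may bound the weights of the five factors of \eqref{e:cell} \emph{after applying} $w^{-1}$. Below, $C$ denotes constants that depend only on $G$, $n$, $E$ and $E_0$.

\begin{enumerate}

\item The first factor becomes $M$. Its weights are $\geq-C$.

\smallskip

\item The space $w^{-1}N_w$ is a quotient of $\fg\ppart/\fri$, and $w^{-1}\fu_w\subset\fri$. So the second factor has non-negative energy. It has degree $0$, so its weights are $\geq0$.

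\smallskip

\item The third factor has level $2h+1$. Its weights are $\geq(2h+1)\frac{|\lambda|^2}{2}-C(1+|\lambda|)$.

\smallskip

\item The fourth factor becomes a line of character $\wh\rho-w^{-1}\wh\rho$ and degree $0$. Its weight is $-h\frac{|\lambda|^2}{2}-(\rho,\lambda)$.

\smallskip

\item The weights of the fifth factor are $\geq j-h\frac{|\lambda|^2}{2}-C|\lambda|$.

\end{enumerate}

\sssec{}

Let us prove (5). Choose a basis of $\fg$ consisting of $T$-eigenvectors. The fifth factor is spanned by wedge products of at least $j$ distinct dual vectors $x_a^*$ with $a\geq m$. If $x$ has $T$-character $\alpha$, then after applying $w^{-1}$ the vector $x_a^*$ has energy $a-(\alpha,\lambda)$ and degree $-1$. Since $m>n$, its weight is at least
$$1+\bigl((a-m)-(\alpha,\lambda)\bigr).$$
The terms $1$ add up to at least $j$. The sum of all the negative values of the expression in parentheses is
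$$-\sum_{(\alpha,\lambda)>0}\frac{(\alpha,\lambda)\bigl((\alpha,\lambda)+1\bigr)}{2}\geq-h\frac{|\lambda|^2}{2}-C|\lambda|,$$
by \eqref{e:Killing}. This proves (5).

\medskip

Adding (1)--(5), we see that the invariants in \eqref{e:cell} have weights at least
$$j+\frac{|\lambda|^2}{2}-C(1+|\lambda|).$$
This is $\geq j-b$ for a constant $b$ independent of $w$, $i$, $j$, $m$ and $m'$. Main Lemma \ref{l:main} is proved.

\qed

\ssec{A vanishing criterion}

\begin{prop} \label{p:vanishing}
Let $M$ be a graded $K$-equivariant complex with trivial action of $Z(G)$, whose restriction to $I$ lies in $\mathcal T_n$. If $\RG(K,M\otimes L)=0$, then $\Av(M)=0$ in $\bH^\hbar$.
\end{prop}

\begin{proof}
By Lemma \ref{l:Rep}, we have $U\Av(M)=\Av(UM)=0$.

\medskip

It suffices to show that $\mathsf H(\BV^\hbar_m\otimes E,M)$ vanishes in each weight $s$, for all $m>n$ and all $E$. For $m'\geq m$, the resolution \eqref{e:Chevalley} gives this complex a finite filtration with graded pieces
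\begin{equation} \label{e:pieces}
\mathsf H\bigl(\BV^\hbar_{m'}\otimes\ext^j(\fk_m/\fk_{m'})\otimes E,\,M\bigr)[-j].
\end{equation}
These filtrations are compatible as $m'$ grows. By Main Lemma \ref{l:main}, only the pieces with $j\leq s+b$ contribute in weight $s$, and this bound does not depend on $m'$.

\medskip

So the weight $s$ part is a finite extension of the colimits of \eqref{e:pieces} over $m'$. For fixed $j$, we may let the two occurrences of $m'$ grow separately. By \eqref{e:corep P}, the colimit is then
$$\colim_{m'}\Hom_{\Rep(I)_\chi}\bigl(\ext^j(\fk_m/\fk_{m'})\otimes E,\,U\Av(M)\bigr)[-j]=0.$$
\end{proof}

\section{Proof of Theorem \ref{t:ff}} \label{s:ff}

\ssec{The Koszul relation}

\sssec{}

Let $m\geq2h$. Let $S_m\subset R_{m+1}$ be the span of the elements
$$P_{i,j},\qquad(m-1)d_i<j\leq md_i.$$
These are the polynomial generators of $R_{m+1}$ that vanish in $R_m$.

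\medskip

Consider a monomial in such an element, with factors of indices $a_1,\dots,a_{d_i}\leq m$. We have
$$\sum_s(m-a_s)=md_i-j<d_i\leq h.$$
So all the indices exceed $m-h$, and at least one of them equals $m$.

\medskip

The first property says that $S_m\subset\Sym(\fa)^K$, where $\fa=\fk_{m-h+1}/\fk_{m+1}$. This Lie algebra is abelian, since $m\geq2h$. So $S_m$ acts on $\BV^\hbar_{m+1}$ from the right by commuting $K$-equivariant endomorphisms. By the second property, their composites with $\BV^\hbar_{m+1}\to\BV^\hbar_m$ vanish. We obtain a map from the Koszul complex
\begin{equation} \label{e:Koszul}
\Kos_m:=\BV^\hbar_{m+1}\otimes\ext^\bullet S_m\to\BV^\hbar_m.
\end{equation}

\begin{prop} \label{p:Koszul}
The map \eqref{e:Koszul} becomes an isomorphism after applying $\Av$, both in $\bH^\hbar$ and, at $\hbar=1$, in $\bH_\kappa$.
\end{prop}

\begin{proof}
Apply $\RG(K,-\otimes L)$ to \eqref{e:Koszul} and reduce modulo $\hbar$. By Proposition \ref{p:classical}, we obtain the Koszul resolution $R_{m+1}\otimes\ext^\bullet S_m\to R_m$. The degrees are bounded below, so the map is a quasi-isomorphism before reduction too.

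\medskip

The cone of \eqref{e:Koszul} lies in $\mathcal T_{m+1}$. By Proposition \ref{p:vanishing}, its average vanishes. The statement at $\hbar=1$ follows by taking fibers in \eqref{e:H}.
\end{proof}

\ssec{Absence of negative Exts}

\sssec{}

Fix $n\geq2h$. For $m>n$ set $\mathsf H_m=\mathsf H(\BV^\hbar_m,\BV^\hbar_n)$. These complexes have the following properties.

\begin{enumerate}

\item[(i)] Their weights are bounded below, uniformly in $m$. This is Main Lemma \ref{l:main} with $j=0$.

\smallskip

\item[(ii)] Their colimit is $\RG(K,\BV^\hbar_n\otimes L)$, as in Lemma \ref{l:colimit}. It lies in cohomological degree $0$, by Proposition \ref{p:classical}.

\smallskip

\item[(iii)] The fiber of $\mathsf H_m\to\mathsf H_{m+1}$ is a finite extension of the complexes $\mathsf H_{m+1}\otimes\ext^jS_m^*[-j]$ with $j\geq1$. This follows from Proposition \ref{p:Koszul}.

\smallskip

\item[(iv)] The weights of $S_m^*$ are positive. Indeed, the vector dual to $P_{i,j}$ has weight $j-nd_i$, and $j>(m-1)d_i\geq nd_i$.

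\end{enumerate}

\begin{lem} \label{l:coconnective}
For $m>n$, the complex $\Hom_{\bH_\kappa}(\Av(\BV_m),\Av(\BV_n))$ lies in cohomological degrees $\geq0$.
\end{lem}

\begin{proof}
We first prove this for the weight $s$ part of $\mathsf H_m$, for all $m>n$ at once, by induction on $s$. Property (i) starts the induction.

\medskip

By (iii), (iv) and the induction hypothesis, the fiber of $\mathsf H_m\to\mathsf H_{m+1}$ in weight $s$ lies in cohomological degrees $\geq1$. So, in weight $s$, the maps $H^q(\mathsf H_m)\to H^q(\mathsf H_{m+1})$ are injective for $q\leq0$. By (ii), these groups vanish for $q<0$.

\medskip

The complex in the lemma is the cone of $\hbar-1$ on $\mathsf H_m$. This operator is injective on any graded $\BC[\hbar]$-module, so the cone also lies in cohomological degrees $\geq0$.
\end{proof}

\ssec{End of the proof}

\sssec{}

For $m\geq2h$, let $F_m$ be the fiber of \eqref{e:comparison}. Proposition \ref{p:Koszul} and its image under $\Psi$ show that
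$$F_m\simeq F_{m+1}\otimes\ext^\bullet S_m^*,$$
where the right-hand side is the Koszul complex. In particular, the fiber of $F_m\to F_{m+1}$ is a finite extension of copies of $F_{m+1}[-j]$ with $j\geq1$.

\sssec{}

Suppose that all $F_m$ with $m>n$ lie in cohomological degrees $\geq q$. By Lemma \ref{l:coconnective}, this holds for $q=0$. Then the maps $H^q(F_m)\to H^q(F_{m+1})$ are injective. Their colimit is zero, by Lemma \ref{l:colimit}. Hence $H^q(F_m)=0$ for all $m>n$.

\medskip

By induction on $q$, we obtain $F_m=0$ for $m>n$. Descending induction on $m$ gives $F_m=0$ for all $m\geq2h$. This proves Theorem \ref{t:ff}, and with it Theorem \ref{t:main}.

\qed

\section{Applications: Whittaker models and opers} \label{s:appl}

\ssec{Proof of Theorem \ref{t:intro}}

\sssec{}

For (a), it remains to show that all blocks of $\bH_\kappa$ are equivalent. Define $A(\eta)$ as in Sect. \ref{s:gen} for every $\eta$ of level $-1$. Each block is generated by the objects $A(\eta)$, for varying $n$, for which the finite part of $\eta$ lies in a given class modulo $Q$.

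\medskip

Let $\gamma$ be an element of the loop group of the adjoint group of $G$ that normalizes $I$. It acts on the central extension of $\LG$ and on the Kac-Moody algebra, and hence on $\bH_\kappa$. It fixes $\wh\rho$ and preserves $t^n\fri$, so it sends $A(\eta)$ to $A(\gamma\eta)$. Such elements permute the dominant weights of level one transitively, and these weights represent all the classes modulo $Q$. This proves (a).

\sssec{} \label{sss:ACL}

For $\kappa\notin\BQ_{\leq0}$, Main Theorem 2 of \cite{ACL} gives an isomorphism of graded vertex algebras
$$\Cos_\kappa\simeq\CW_{\kappa/(\kappa+1)}.$$
This also holds for $\kappa=0$. Indeed, $\Cos_0$ contains the center $(\BV_0)^K\simeq\CW_0$ of the critical vertex algebra. The two have the same character, by \cite{FF} and Proposition \ref{p:classical}.

\medskip

We must also compare the renormalizations. The category $\CW_\ell\md$ of \cite{Ra1} is defined as in Sect. \ref{sss:ren}, using generalized vacuum modules $\CW_\ell^m$. These are graded by energy. They carry Kazhdan-Kostant filtrations with associated graded $R_m$, on which the generating field of conformal weight $d_i$ acts by the elements $P_{i,j}$. The proof of Lemma \ref{l:universal}(b) uses only these properties. So, for $m\geq1$, the module $\CW_\ell^m$ also corepresents $m$-bounded vectors, and hence corresponds to $\BW_m$. For $m=0$ both are vacuum modules.

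\medskip

Together with the affine Skryabin theorem $\Whit(\KM_\ell)\simeq\CW_\ell\md$, this proves (b) for $\kappa\notin\BQ_{<0}$.

\sssec{}

The category dual to $\KM_\kappa$ is $\KM_{-\kappa}$, with the action twisted by the modular character \cite{Ra2}. Passing to dual functors, we obtain an equivalence
\begin{equation} \label{e:symmetry}
\bH_\kappa\simeq\bH_{-\kappa-1}.
\end{equation}
Let $\kappa<-1$ be rational. Then $-\kappa-1>0$, so $\bH_\kappa$ is a sum of $|Z(G)|$ copies of $\CW_{(\kappa+1)/\kappa}\md$. The latter is equivalent to $\CW_{\kappa/(\kappa+1)}\md$, by categorical Feigin-Frenkel duality \cite{Ra1}. This completes the proof of (b).

\qed

\ssec{Two consequences}

\sssec{}

At the critical level, the W-algebra is the algebra of functions on opers for the dual group $\check G$ \cite{FF}. So Sect. \ref{sss:ACL} and \eqref{e:symmetry} describe the equivariant functors from level $1$ to the critical level, and from the critical level to level $-1$.

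\begin{cor}
Each of the categories
$$\Funct_\LG(\KM_1,\KM_0)\quad\text{and}\quad\Funct_\LG(\KM_0,\KM_{-1})$$
is a direct sum of $|Z(G)|$ copies of the category of ind-coherent sheaves on the space of $\check G$-opers on the punctured disc.
\end{cor}

\sssec{}

The Skryabin theorem makes affine Harish-Chandra bimodules of level $\ell$ act on $\CW_\ell\md$. Composition of functors in Theorem \ref{t:intro} provides two further actions.

\begin{cor}
Let $\kappa\notin\BQ\cap[-1,0)$. The monoidal categories of affine Harish-Chandra bimodules of levels $\kappa$ and $\kappa+1$ act on the sum of $|Z(G)|$ copies of $\CW_{\kappa/(\kappa+1)}\md$, on the left and on the right, respectively. The two actions commute.
\end{cor}

\end{document}
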